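\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname*{osc}}

\begin{document}

\title{Fourier decay of harmonic measure and homogenization of the Dirichlet problem in rough domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

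\begin{abstract}
We study the Dirichlet problem with rapidly oscillating periodic data in domains whose boundary need not have a normal at any point. We prove that the Fourier transform of harmonic measure of every bounded simply connected, or countably connected, planar domain tends to zero along almost every ray. Hence the problem for the Laplacian homogenizes for almost every orientation of the period lattice. This is false for general planar domains, while for $d\geq 3$ it holds in every bounded domain, and for systems, with rate $o(\e^{(d-3)/2})$. We also treat equations with oscillating measurable coefficients, in simply connected planar domains and in domains with capacity density. There, for almost every orientation, the solution is asymptotically determined by the distribution of the shape of the boundary at scale $\e$. This gives homogenization in snowflake domains.
\end{abstract}

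\section{Introduction and main results}

Dirichlet problems with rapidly oscillating data describe the boundary layers of periodic homogenization, see \cite{BLP}. Unlike homogenization in the interior, which takes place in every domain, homogenization of the data depends on how the boundary lies with respect to the period lattice. The basic question is for which domains it occurs, and what determines the limit.

Consider first a harmonic function in a bounded domain $D\subset\R^d$ with boundary values $g(x/\e)$, where $g(y)=\sum_m c_me^{im\cdot y}$ is periodic. If $\omega^x$ is harmonic measure, then
\begin{equation}\label{poisson}
u_\e(x)=\int_{\partial D}g(y/\e)\,d\omega^x(y)=\sum_m c_m\,\widehat{\omega^x}(m/\e),
\qquad \widehat\mu(\xi):=\int e^{i\xi\cdot y}d\mu(y).
\end{equation}
So homogenization amounts to the decay of $\widehat{\omega^x}$ along the rays through the frequencies of $g$. Aleksanyan, Shahgholian and Sj\"olin \cite{ASS1}, whose paper is our starting point, obtained this decay by stationary phase. They proved the interior rate $\e^{(d-1)/2}$ for non-oscillating systems in smooth uniformly convex domains; see also \cite{ASS2}.

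When the operator oscillates too, homogenization in such domains is due to G\'erard-Varet and Masmoudi \cite{GM}, and the effective data is a function of the normal. Nearly optimal rates and regularity of the effective data were found in \cite{AKMP,SZ1,SZ2}, and domains of finite type were treated in \cite{Z}. The most general domains we know of are those of Kim, Lee and Shahgholian \cite{KLS}. They require the normal to be irrational almost everywhere, and the boundary to be $C^1$ for constant coefficients, or $C^{1,\mu}$ for smooth oscillating ones. See \cite{F} for non-divergence equations, and \cite{SZ3} for uniform estimates with measurable coefficients in Lipschitz domains.

All these convergence proofs use the tangent planes of the boundary. We show here that tangent planes are not needed, and that for a generic orientation of the lattice the boundary needs no smoothness or rectifiability at all. We consider the problem
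\begin{equation}\label{fixed}
\dv(A(x)\nabla u_\e)=0\ \text{ in }D,\qquad u_\e=g(x/\e)\ \text{ on }\partial D,
\end{equation}
and the problem with oscillating coefficients
\begin{equation}\label{osc}
\dv(A(x/\e)\nabla u_\e)=0\ \text{ in }D,\qquad u_\e=g(x/\e)\ \text{ on }\partial D.
\end{equation}

\subsection{Assumptions}
The domain $D\subset\R^d$, $d\geq2$, is always bounded. The first two assumptions below apply to both problems, and the last two only to \eqref{osc}.

\begin{itemize}
\item[i] (Periodicity) The function $g$ is continuous and periodic with respect to a lattice $\Lambda$. Its mean is $\overline g$, and its frequencies lie in $\Lambda^*=\{m: m\cdot\Lambda\subset2\pi\Z\}$.
\item[ii] (Ellipticity) The coefficients are real, bounded and measurable, and $A\xi\cdot\xi\geq c|\xi|^2$ for some $c>0$. For a system, $\xi$ ranges over all matrices.
\item[iii] (Normalization) In \eqref{osc} the equation is scalar, $A$ is $\Lambda$-periodic, and coordinates are chosen so that the homogenized operator is the Laplacian. A linear change of variables always achieves the latter.
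\item[iv] (Thickness) If $d=2$, then $D$ is simply connected. If $d\geq3$, then $K=D^c$ satisfies the capacity density condition
\begin{equation}\label{cdc}
\operatorname{cap}(K\cap\overline B(y,r))\geq c_0r^{d-2},\qquad y\in K,\ r>0.
\end{equation}
\end{itemize}

We say that $\Lambda$ \emph{avoids} a set $\cN\subset S^{d-1}$ if $m/|m|\notin\cN$ for all nonzero $m\in\Lambda^*$. If $\cN$ has measure zero, then almost every rotation of any lattice avoids $\cN$. Already for a polygon some directions have to be excluded.

Our first result concerns the Laplacian in the plane.

\begin{theorem}[Planar domains]\label{T1}
Let $D\subset\R^2$ be simply connected or countably connected. More generally, assume only that the one-point components of $D^c$ form a set of harmonic measure zero. Then there is a set $\cN\subset S^1$ of measure zero such that
\begin{equation}\label{decay}
\lim_{t\to\infty}\widehat{f\omega^x}(t\theta)=0\qquad\text{for all }\theta\notin\cN,\ x\in D,\ f\in L^1(\omega^x).
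\end{equation}
If $\Lambda$ avoids $\cN$, the harmonic functions $u_\e$ with data $g(x/\e)$ converge to $\overline g$ locally uniformly.

For simply connected $D$ and every $\delta>0$ one has, with $C_\delta$ depending only on $\delta$,
\begin{equation}\label{universal}
\int_{S^1}\#\Big\{k\geq0:\ \sup_{2^k\leq t\,d(x)\leq2^{k+1}}|\widehat{\omega^x}(t\theta)|\geq\delta\Big\}\,d\theta\leq C_\delta,
\end{equation}
where $d(x)=\dist(x,\partial D)$. On the other hand, there is a bounded planar domain for which $\widehat{\omega^x}$ tends to zero along no ray.
\end{theorem}

This lies beyond the reach of Marstrand's projection theorem. For instance, harmonic measure of the von Koch snowflake is carried by a set of zero length (see \cite{GaM}), so all its projections are singular. In higher dimensions Kaufman's energy method \cite{Ka} does apply, and gives the following version of the pointwise estimate of \cite{ASS1}.

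\begin{theorem}[Arbitrary domains, $d\geq3$]\label{T2}
Let $D\subset\R^d$, $d\geq3$, be any bounded domain, and let $g$ be smooth. Let \eqref{fixed} be a scalar equation, or a system with uniformly continuous coefficients. For $R\in SO(d)$ let $u_\e$ be the solution with $u_\e-g(R^T\cdot/\e)\in H^1_0(D)$. Then for almost every $R$,
$$
\sup_{x\in D}\ d(x)^{d-1}\,|u_\e(x)-\overline g|=o\big(\e^{(d-3)/2}\big),\qquad \e\to0.
$$
\end{theorem}

For \eqref{osc} we need a substitute for the normal and for the half-space cell problem. Let $Z_r$ be the first point at which Brownian motion started at $x$ is at distance $r$ from $\partial D$. The \emph{scenery at scale $r$} is the random closed set
$$
K_r=r^{-1}(D^c-Z_r).
$$
Its law depends only on $D$, $x$ and $r$. For a closed set $K$, thick in the sense of Section \ref{not}, and $\tau\in\R^d/\Lambda$, let $w$ be the bounded solution of
\begin{equation}\label{cell}
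\dv(A(y+\tau)\nabla w)=0\ \text{ in }K^c,\qquad w=g(y+\tau)\ \text{ on }K.
\end{equation}
Set $\Phi(K,\tau)=w(0)$, and let $\overline\Phi(K)$ be its mean over $\tau$. Finally, let $u_\e^\tau$ solve \eqref{osc} with $x/\e$ replaced by $x/\e+\tau$, and let $\overline u_\e$ be its mean over $\tau$.

\begin{theorem}[Oscillating coefficients]\label{T3}
Let $D$ satisfy {\rm iv}. There is a set $\cN\subset S^{d-1}$ of measure zero, depending only on $D$, with the following property. If $\Lambda,A,g$ satisfy {\rm i--iii} and $\Lambda$ avoids $\cN$, then $u_\e^\tau-\overline u_\e\to0$ locally uniformly in $D$ and uniformly in $\tau$. Moreover, for all $x\in D$ and $M\geq1$,
\begin{equation}\label{formula}
\limsup_{\e\to0}\big|u_\e(x)-\E_x\overline\Phi(MK_{M\e})\big|\leq CM^{-\gamma}\|g\|_\infty,
\end{equation}
where $C,\gamma>0$ depend only on $d$, $\Lambda$, $c_0$ and the bounds in {\rm ii}.
\end{theorem}

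In particular, $u_\e$ converges whenever the sceneries converge in law. Our last theorem identifies the limit in two opposite situations, and shows that some condition on the sceneries is needed.

We call $D\subset\C$ a \emph{self-similar quasidisc with group $G$} if the following holds. There are contractions $f_i(z)=a_iz+b_i$ and an oriented Jordan arc $\Gamma$ which is the concatenation of $f_1(\Gamma),\dots,f_p(\Gamma)$. The group $G$ is the closed subgroup of $\C^*$ generated by the $a_i$. The boundary $\partial D$ is a quasicircle, and is a concatenation of finitely many arcs $a\Gamma+a'$ with $a\in G$, $a'\in\C$.

\begin{theorem}[The limit]\label{T4}
In the setting of Theorem \ref{T3} the following hold.
\begin{itemize}
\item[(a)] The limit $g^*(n)=\lim_{M\to\infty}\overline\Phi(\{y\cdot n\geq M\})$ exists uniformly in $n\in S^{d-1}$. If for $\omega^x$-almost every $y$ the sets $r^{-1}(D^c-y)$ converge to a half-space $\{z\cdot n(y)\geq0\}$ as $r\to0$, then $u_\e(x)\to\int g^*(n)\,d\omega^x$.
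\item[(b)] If $D$ is a self-similar quasidisc, then $u_\e-\varphi(\e)\to0$ locally uniformly, where $\varphi$ is a continuous function on $(0,\infty)$ and $\varphi(a\e)=\varphi(\e)$ for all positive $a\in G$. If $G\supset(0,\infty)$, then $u_\e$ converges to a constant.
\item[(c)] There are a bounded simply connected $D\subset\R^2$ and smooth $A,g$ such that $u_\e$ has no limit, for almost every rotation of the medium $(\Lambda,A,g)$.
\end{itemize}
\end{theorem}

Part (a) recovers the effective data of \cite{GM,KLS} for scalar equations. For an example of (b), build a snowflake on an equilateral triangle by repeatedly replacing the middle portion of each side, of relative length $\ell\leq1/3$, by two sides of an equilateral triangle. Then $G$ contains $(1-\ell)/2$ and $\ell^2$. So for all but countably many $\ell$, problem \eqref{osc} homogenizes to a constant. For the classical snowflake, $\varphi(3\e)=\varphi(\e)$.

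We do not describe $\cN$ explicitly, and we do not claim that the exponent in Theorem \ref{T2} is optimal. The other three theorems use the maximum principle and do not cover systems.

\vspace{3mm}
\noindent
{\bf Ideas in the proof:} The main step is Lemma \ref{main}. It says that along almost every ray the phase $e^{i\xi\cdot Z_r}$, $|\xi|\approx1/r$, becomes uncorrelated with the scenery. In the plane this is a borderline statement, since about $t$ unit discs of resonant frequencies at distance $t$ from the origin suffice to block every ray.

We follow a Brownian path and divide the scales into blocks. A block lasts as long as harmonic measure, seen from the start of the block, stays close to one line. Within a block, simple connectivity confines the resonant frequencies to boundedly many strips. At the end of a block the boundary leaves its line, and this removes a fixed proportion of the frequencies. A martingale argument shows that this gain occurs in all but boundedly many blocks. The Hayman--Wu theorem then allows us to sum over the scales inside a long block.

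The counting follows the pattern of the Erd\H{o}s--Kahane argument (see \cite{PSS}), and the gain uses an idea of Hal\'asz \cite{Ha}. The closest Fourier-analytic result is Khalil's theorem \cite{Kh}, which gives decay outside a sparse set of frequencies for measures that are not concentrated near hyperplanes at most scales. That hypothesis is not available here, since a boundary may be flat at nearly all scales and still be non-rectifiable.

\section{Preliminaries}

\subsection{Notation}\label{not}
Let $\cK$ be the class of \emph{thick} sets. These are the nonempty closed $K\subset\R^d$ such that $K\cup\{\infty\}$ is connected if $d=2$, and such that \eqref{cdc} holds if $d\geq3$. This class is invariant under similarities. Let $\cX=\{K\in\cK:\dist(0,K)=1\}$, with the spherical Hausdorff distance between the sets $K\cup\{\infty\}$. Convergence in $\cX$ means locally uniform convergence of the distance functions. Connectedness and \eqref{cdc} pass to limits, so $\cX$ is compact. By $\cC$ we denote the separable space of continuous $\Psi:\cX\to\C$ that depend only on the component of $K^c$ containing $0$.

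Given $K\in\cK$, which is $D^c$ unless stated otherwise, we write $d(z)=\dist(z,K)$. Under $\P_z$, the process $W_t$ is Brownian motion from $z$, with filtration $\cF_t$. It first hits $K$ at the time $T$ and the point $Y=W_T$. For $r\leq d(z)$ we let $T_r$ be the first time that $d(W_t)=r$, and set $Z_r=W_{T_r}$ and $K_r=r^{-1}(K-Z_r)\in\cX$. The letters $C,c$ denote positive constants which may change from line to line.

\subsection{Preliminary tools}
We use the classical boundary estimate for thick sets, see \cite[Chapter 6]{HKM}. If $y\in K$, and $w$ is bounded and continuous in $B(y,\rho)$ and solves a scalar equation satisfying ii in $B(y,\rho)\setminus K$, then
\begin{equation}\label{holder}
\osc_{B(y,s)}w\leq C\osc_{K\cap B(y,\rho)}w+C(s/\rho)^\alpha\|w\|_\infty,\qquad 0<s<\rho,
\end{equation}
for some $\alpha>0$. In particular,
\begin{equation}\label{tail}
\P_z\Big(\sup_{t\leq T}|W_t-z|\geq s\,d(z)\Big)\leq Cs^{-\alpha}.
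\end{equation}
In the plane Beurling's estimates \cite[Chapter III]{GaM} give \eqref{tail} with $\alpha=1/2$, and, with an absolute constant $C_0$,
\begin{equation}\label{beurling}
\E_z|e^{i\zeta\cdot Y}-e^{i\zeta\cdot z}|\leq C_0(|\zeta|d(z))^{1/2},\qquad
\P_z(Y\in B(y,\rho))\leq C_0(\rho/d(z))^{1/2}.
\end{equation}

\begin{lem}\label{cont}
{\rm (a)} Let $K^j\to K$ in $\cX$ and $r_j\to r$ in $(0,1]$. Then, for one Brownian path from $0$, $Z^j_{r_j}\to Z_r$ almost surely and $Y^j\to Y$ in probability. In particular the function
$$
h(K,v):=\E_0e^{iv\cdot Y}
$$
is continuous on $\cX\times\R^d$, and $h(\cdot,v)\in\cC$.

{\rm (b)} For $K\in\cK$, problem \eqref{cell} has a unique bounded continuous solution, whose modulus of continuity is independent of $K$ and $\tau$. The function $\Phi(\lambda K,\tau)$ is continuous in $(\lambda,K,\tau)\in(0,\infty)\times\cX\times\R^d/\Lambda$, and belongs to $\cC$ as a function of $K$.
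\end{lem}

\begin{proof}
(a) Before $T_r$ we have $d(W_t)>r$. The set $\{d<r\}$ contains a ball with $Z_r$ on its boundary, so the path enters it immediately after $T_r$. Hence $T^j_{r_j}\to T_r$. The claim about $Y^j$ follows by taking $r$ small and using \eqref{tail}.

(b) Solve the problem with $K\cup B(0,\rho)^c$ in place of $K$. The solutions are bounded by $\|g\|_\infty$, and are equicontinuous by \eqref{holder} and the De Giorgi--Nash estimate. Letting $\rho\to\infty$ gives existence. Uniqueness, in each component of $K^c$ separately, follows from \eqref{holder} with $\rho\to\infty$. If $(\lambda_j,K^j,\tau_j)$ converges, then $A(\cdot+\tau_j)$ converges in $L^2_{loc}$. By equicontinuity and Caccioppoli's inequality, every limit of the corresponding solutions solves the limit problem. Uniqueness gives the continuity of $\Phi$.
\end{proof}

From homogenization theory we need only the following standard fact. If $A$ satisfies ii and iii, and $\dv(A\nabla w)=0$ in $B(z,\rho)$ with $\rho\geq1$, then there is a harmonic function $v$ in $B(z,\rho/4)$ with
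\begin{equation}\label{interior}
\sup_{B(z,\rho/8)}|w-v|\leq C\rho^{-\gamma}\sup_{B(z,\rho)}|w|.
\end{equation}
This is the algebraic $L^2$ convergence rate for bounded measurable periodic coefficients (see \cite{Sh}), interpolated with the De Giorgi--Nash estimate.

\begin{lem}\label{mean}
Let $K\in\cK$ and let $w$ solve \eqref{cell}. Then
$$
|w(z)-\E_zw(Z_r)|\leq Cr^{-\gamma}\|g\|_\infty,\qquad 1\leq r\leq d(z).
$$
\end{lem}

\begin{proof}
Let $\sigma_0=0$, $x_j=W_{\sigma_j}$, and let $\sigma_{j+1}$ be the first time after $\sigma_j$ that $W$ leaves $B(x_j,d(x_j)/8)$. Apply \eqref{interior} and optional stopping between the times $\sigma_j\wedge T_r$ and $\sigma_{j+1}\wedge T_r$. Summing over $j$ gives
$$
|w(z)-\E_zw(Z_r)|\leq C\|g\|_\infty\,\E_z\sum_{j:\,d(x_j)\geq r}d(x_j)^{-\gamma}.
$$
Each step decreases $d$ by the factor $15/16$ with probability at least $c$. By \eqref{tail}, once $d$ is a small multiple of $\rho$, it stays below $\rho$ until time $T$ with probability at least $1/2$. Hence the number of $j$ with $\rho\leq d(x_j)<2\rho$ has a geometric tail, uniformly in $\rho$. Now sum over $\rho=r,2r,4r,\dots$.
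\end{proof}

In the next four lemmas $d=2$. For a unit vector $\nu$, let $\cH(\nu)$ be the set of $K\in\cX$ for which the component of $0$ in $K^c$ is the half-plane $\{y\cdot\nu<1\}$. Each $\Psi\in\cC$ is constant on $\cH(\nu)$, and
\begin{equation}\label{cauchy}
|h(K,v)|=e^{-|v\cdot\nu^\perp|},\qquad K\in\cH(\nu).
\end{equation}
Given a line $L$, we denote by $\nu(y)$ the unit normal to $L$ pointing from $y$ towards $L$. On $L$ itself we fix either normal.

\begin{lem}\label{flat}
For every $\delta>0$ there is $\kappa>0$ with the following property. Let $K\in\cK$, $z\notin K$, and let $L$ be a line. If
\begin{equation}\label{flathyp}
r\leq\kappa\,d(z)\quad\text{and}\quad\E_z\min\big(1,\dist(Y,L)/r\big)\leq\kappa,
\end{equation}
then, with probability at least $1-\delta$, the set $K_r$ is within distance $\delta$ of $\cH(\nu(Z_r))$.
\end{lem}

\begin{proof}
First let $K\in\cX$, $z=0$, and suppose that $Y\in L$ almost surely. Let $\Omega$ be the component of $0$ in $K^c$. By \eqref{tail} the support of harmonic measure is all of $\partial\Omega$, so $\partial\Omega\subset L$. Thus either $\Omega$ is a half-plane bounded by $L$, or $K\subsetneq L$. In the first case $K_s\in\cH(\nu(Z_s))$ for all $s\leq1$.

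In the second case $K\cup\{\infty\}$ is an arc of the circle $L\cup\{\infty\}$, so $K$ has at most two endpoints. By \eqref{tail} and \eqref{beurling}, $Z_s$ lies within $\sqrt s$ of an endpoint with probability at most $Cs^{1/4}$. Otherwise $\dist(Z_s,L)=s$, and $K_s$ agrees in $B(0,s^{-1/2})$ with the line $\{y\cdot\nu(Z_s)=1\}$. So we can fix $s=s(\delta)$ such that, in both cases, with probability at least $1-\delta/4$ we have $Z_s\notin L$ and $K_s$ is within $\delta/2$ of $\cH(\nu(Z_s))$.

Next, there is $\kappa'>0$ such that, if $r=s\,d(z)$ and the expectation in \eqref{flathyp} is at most $\kappa'$, the conclusion holds with probability at least $1-\delta/2$. Otherwise we take a sequence of counterexamples with $\kappa'\to0$, normalized so that $z=0$, $K^j\in\cX$ and the lines $L_j$ are horizontal. By \eqref{tail} the distances $\dist(0,L_j)$ are bounded. Along a subsequence $K^j\to K$ and $L_j\to L$. By Lemma \ref{cont} we have $Y\in L$ and $K^j_s\to K_s$ almost surely, which contradicts the choice of $s$.

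In general we apply this at the point $Z_{r/s}$. By Markov's inequality its hypothesis holds there outside an event of probability $\kappa/\kappa'$. So $\kappa=\min(s,\delta\kappa'/2)$ works.
\end{proof}

A flat piece of the boundary may be accessible from both sides. The next lemma shows that the path rarely changes side.

\begin{lem}\label{flips}
Let $D$ be simply connected, $z\in D$, and let $L$ be a line. For $2^{-k}\leq d(z)$ set $\nu_k=\nu(Z_{2^{-k}})$. Then $\sum_k\P_z(\nu_k\neq\nu_{k+1})\leq C$, with $C$ absolute.
\end{lem}

\begin{proof}
Let $G_D$ be the Green function, and set $U(z)=\int_{L\cap D}G_D(z,y)\,d(y)^{-1}|dy|$. Let $\psi$ map $D$ conformally onto the unit disc with $\psi(z)=0$. By Koebe's theorems, the part of the integral over $B(z,d(z)/2)$ is bounded, and outside this disc
$$
G_D(z,y)\leq C(1-|\psi(y)|)\leq C\,d(y)|\psi'(y)|.
$$
The Hayman--Wu theorem \cite{HW} states that the length of $\psi(L\cap D)$ is bounded by an absolute constant. Hence $0\leq U\leq C$.

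Let $\sigma_1$ be the first time that $W$ is on $L$, and $\sigma_1'$ the next time that it leaves the disc $B(W_{\sigma_1},d(W_{\sigma_1})/4)$. Let $\sigma_2$ be the first time from then on that it is on $L$, and so on. Let $N$ be the number of $j$ with $\sigma_j<T$. The function $U$ is superharmonic. At $y\in L\cap D$ it exceeds its mean over the boundary of $B=B(y,d(y)/4)$ by $\int_{L\cap B}G_B(y,y')\,d(y')^{-1}|dy'|\geq c$. Optional stopping gives $c\,\E_zN\leq U(z)\leq C$.

If $\nu_k\neq\nu_{k+1}$, then $[T_{2^{-k}},T_{2^{-k-1}}]$ meets one of the intervals $[\sigma_j,\sigma'_j]$. On such an interval $d(W_t)$ varies by a factor less than $2$, so each $j$ accounts for at most two values of $k$.
\end{proof}

Let $V=Y-Y'$, where $Y'$ is an independent copy of $Y$. For a unit vector $n$ and $0<t\leq\infty$ we measure flatness by
$$
\beta_z(n,t)=\E_z\min(1,t|n\cdot V|),\qquad\beta_z(t)=\min_{|n|=1}\beta_z(n,t),
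$$
with the convention $\infty\cdot0=0$. These are nondecreasing in $t$, and continuous for $t<\infty$. Fixing a suitable value of $Y'$, we find a line $L\perp n$ with
\begin{equation}\label{line}
\E_z\min(1,t\dist(Y,L))\leq\beta_z(n,t).
\end{equation}

\begin{lem}\label{strips}
Let $0<\delta\leq1$ and $b\geq2$. There are $M\geq1$ and $\kappa_0\in(0,1/20)$ such that $\beta_z(n,t)\leq\kappa_0$ implies the following.
\begin{itemize}
\item[(a)] $|\E_ze^{i\zeta\cdot Y}|\leq\delta^2/2$ whenever $|\zeta|\leq2bt$ and $|\zeta\cdot n^\perp|\geq M/d(z)$.
\item[(b)] For every random variable $f$ with $|f|\leq1$, the set of $|\zeta|\leq bt$ with $|\E_z[fe^{i\zeta\cdot Y}]|\geq\delta$ is covered by at most $2/\delta^2$ strips parallel to $n$, each of width $2M/d(z)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Write $\zeta=un^\perp+sn$, and set $a=\log(8/\delta^2)$ and $r=a/|u|$. By \eqref{line}, $e^{isn\cdot Y}$ is within $2b\kappa_0$ of a unimodular constant in $L^1$. Conditioning on $\cF_{T_r}$ we get
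$$
|\E_ze^{i\zeta\cdot Y}|\leq2b\kappa_0+\E_z|h(K_r,run^\perp)|.
$$
Here $r\leq a\,d(z)/M$ and $1/r\leq2bt$, so Lemma \ref{flat} applies when $M$ is large and $\kappa_0$ is small. By \eqref{cauchy} and the continuity of $h$, the last term is then as close as we wish to $e^{-a}=\delta^2/8$.

(b) Let $\zeta_1,\dots,\zeta_p$ belong to the set, with $|(\zeta_j-\zeta_l)\cdot n^\perp|\geq M/d(z)$ for $j\neq l$. For suitable unimodular $c_j$, the Cauchy--Schwarz inequality and (a) give
$$
p^2\delta^2\leq\E_z\Big|\sum_jc_je^{i\zeta_j\cdot Y}\Big|^2\leq p+p^2\delta^2/2.
$$
So $p\leq2/\delta^2$, and a maximal such family gives the strips.
\end{proof}

Fix $M$ and $0<\kappa\leq\kappa_0$ as in Lemma \ref{strips}. Call $z$ \emph{flat} if $\beta_z(M/d(z))\leq\kappa$. In that case we set
$$
t(z)=\sup\{t:\beta_z(t)\leq\kappa\}\in[M/d(z),\infty],
$$
and, by compactness, choose $n(z)$ with $\beta_z(n(z),t(z))\leq\kappa$. If $z$ is not flat, we set $t(z)=M/d(z)$ and take any $n(z)$. In both cases conclusion (b) holds for $t=t(z)$, with a number of strips depending only on $b$ and $\delta$. The next lemma is the gain obtained where flatness ends.

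\begin{lem}\label{gain}
There are $q\in(0,1/2]$ and $\eta>0$, depending only on $M$ and $\kappa$, with the following property. Suppose that $t(z)<\infty$. Let $S$ be a $q/d(z)$-separated subset of a disc of radius $t(z)$, such that
$$
\E_z|e^{i(\xi-\xi')\cdot V}-1|\leq\eta\qquad\text{for all }\xi,\xi'\in S.
$$
Then $\#S\leq t(z)d(z)/(2q)$.
\end{lem}

\begin{proof}
Normalize $d(z)=1$ and write $t=t(z)$. By \eqref{tail} there is $H=H(\kappa)\geq1$ with $\P(|V|>H)\leq\kappa/2$. The function
$$
N(\zeta)=\E\big[|e^{i\zeta\cdot V}-1|;\ |V|\leq H\big]
$$
is even, subadditive and $H$-Lipschitz, and $N\leq\eta$ on $S-S$. We choose first $q$ and then $\eta$ sufficiently small.

\noindent\textbf{Case 1.} $z$ is not flat.

Then $t=M$, and $\E[M|n\cdot V|;|V|\leq H]\geq\kappa/2$ for all unit $n$. Hence $N(\zeta)\geq\kappa|\zeta|/(4M)$ for $|\zeta|\leq1/H$. If $\eta<\kappa q/(4M)$, it follows that $S$ is $1/H$-separated. Thus $\#S\leq C(MH)^2\leq M/(2q)$ for small $q$.

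\noindent\textbf{Case 2.} $z$ is flat.

Then $t\geq M$ and $\beta_z(t)=\kappa$. Put $n=n(z)$ and $N(u,s)=N(un^\perp+sn)$. For $|s|\leq4t$ we have $N(0,s)\leq4\kappa<1/4$. For $M\leq|u|\leq4t$, Lemma \ref{strips}(a) gives
$$
N(u,0)\geq1-|\E e^{iun^\perp\cdot Y}|^2-\kappa\geq1/2.
$$
Subadditivity now yields
\begin{gather}
|u|,|s|\leq4t\ \text{ and }\ N(u,s)\leq1/4\quad\Longrightarrow\quad|u|\leq M,\label{N1}\\
N(u,0)\geq|u|/(6M)\qquad\text{for }|u|\leq3M.\label{N2}
\end{gather}
For \eqref{N2} with $0<|u|<M$, use an integer multiple of $u$ in $[M,2M]$.

Set $\mu(s)=\min_{|u|\leq M}N(u,s)$, let $u(s)$ be a minimizer, and let $\mu^*=\max_{[0,t]}\mu$. We claim that
\begin{equation}\label{mustar}
\mu^*\geq\kappa_1:=c\kappa/(MH).
\end{equation}
If $s,s'\geq0$ and $s+s'\leq t$, then subadditivity and \eqref{N2} give
$$
|u(s+s')-u(s)-u(s')|\leq\iota:=18M\mu^*.
$$
As in Hyers' theorem on almost additive functions, $u$ is then almost linear. Indeed, $v(s)=u(s)-su(t)/t$ satisfies the same inequality, is bounded, and vanishes at $t$. Comparing $v(s)$ with $v(2s)$ gives $|v(s)|\leq(\sup|v|+\iota)/2$ for $s\leq t/2$. Comparing $v(s)$ with $v(t-s)$ gives $|v(s)|\leq(\sup|v|+3\iota)/2$ for $s\geq t/2$. So $\sup|v|\leq3\iota$.

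With $n'=n+(u(t)/t)n^\perp$ we obtain $N(sn')\leq55MH\mu^*$ for $0\leq s\leq t$. Average over $s$, and use $t^{-1}\int_0^t|e^{isa}-1|\,ds\geq c\min(1,t|a|)$ and $|n'|\geq1$. This gives
$$
55MH\mu^*\geq c\,(\beta_z(t)-\kappa/2)=c\kappa/2,
$$
which proves \eqref{mustar}. We may assume $\kappa_1\leq1/4$.

Fix an integer $J\geq200MH$. Since $\mu$ is continuous and $\mu(0)=0$, there are $s_1,\dots,s_J\in[0,t]$ with $\mu(s_j)=j\kappa_1/J$. Take $q<\kappa_1/(2J)$ and $\eta<q/(24M)$, and set $q'=q/(24MH)$. We claim that the numbers
\begin{equation}\label{numbers}
\xi\cdot n+s_j,\qquad\xi\in S,\ 1\leq j\leq J,
\end{equation}
are $q'$-separated. Suppose that $|(\xi-\xi')\cdot n+s_l-s_j|\leq q'$ with $l\leq j$, and write $\xi-\xi'=un^\perp+sn$. By \eqref{N1}, $|u|\leq M$. If $l<j$, then
$$
N(u+u(s_l),s_j)\leq\eta+\mu(s_l)+Hq'<\mu(s_j)\leq1/4.
$$
By \eqref{N1} we have $|u+u(s_l)|\leq M$, which contradicts the definition of $\mu(s_j)$. If $l=j$ and $\xi\neq\xi'$, then $|s|\leq q'$ and $|u|\geq q/2$. Now \eqref{N2} gives $N(u,s)\geq q/(12M)-Hq'>\eta$, again a contradiction.

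The numbers \eqref{numbers} lie in an interval of length $3t$. Hence $J\,\#S\leq3t/q'+1\leq100MHt/q$, and the lemma follows.
\end{proof}

We come to the main lemma, in which $d\geq2$. Let $D$ satisfy iv, and fix $x\in D$, $b\geq2$ and $\Psi\in\cC$. For $k\geq0$ set $r_k=2^{-k}d(x)$ and
$$
\cA_k=\{\xi:\ 1/b\leq r_k|\xi|\leq b\},\qquad
F_k(z,\xi)=\E_z\big[e^{i\xi\cdot Z_{r_k}}\Psi(K_{r_k})\big]\quad(d(z)\geq r_k).
$$

\begin{lem}\label{main}
For $\delta>0$ let $E_k=\{\xi/|\xi|:\ \xi\in\cA_k,\ |F_k(x,\xi)|\geq\delta\}$. Then
$$
\sum_{k\geq0}|E_k|<\infty.
$$
If $d=2$, the sum is bounded by a constant depending only on $b$, $\delta$ and $\Psi$.
\end{lem}

\begin{proof}
We may assume $|\Psi|\leq1$, $\delta\leq1$ and $d(x)=1$.

\noindent\textbf{Case 1.} $d\geq3$.

Let $r=r_k$ be small and $d(y)=r$. On $B(y,r/2)$ we have $G_D(\cdot,y)\geq cr^{2-d}$, while $G_D(x,y)\leq Cr^\alpha$ by \eqref{holder}. So the path hits $B(y,r/2)$ before time $T$ with probability at most $Cr^{d-2+\alpha}$. Thus $F_k(x,\cdot)$ and its first derivatives are Fourier transforms of measures $\mu$ of bounded total variation, such that $|\mu|(B)\leq Cr^{d-2+\alpha}$ for all balls $B$ of radius $r$. For such a measure, Plancherel's theorem applied to a mollification gives $\int_{\cA_k}|\widehat\mu|^2\leq Cr^{-d}r^{d-2+\alpha}$. By the Sobolev inequality on each ray,
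$$
\delta^2|E_k|\leq\int_{S^{d-1}}\sup_{t\theta\in\cA_k}|F_k(x,t\theta)|^2d\theta
\leq Cr^{d-1}\int_{\cA_k}\big(|F_k|^2+|\nabla_\xi F_k|^2\big)\leq Cr^{d-3+\alpha},
$$
which is summable in $k$.

\noindent\textbf{Case 2.} $d=2$.

\emph{Step 1. The blocks.} Let $M,\kappa_0$ be given by Lemma \ref{strips} with $\delta_1=\delta e^{-b}/16$ in place of $\delta$. For $|v|\leq b$ let $c(\nu,v)$ be the constant value of $\Psi/h(\cdot,v)$ on $\cH(\nu)$. By \eqref{cauchy}, $|c(\nu,v)|\leq e^b$. By Lemma \ref{flat} and uniform continuity we can fix $\kappa\leq\kappa_0$ such that \eqref{flathyp} implies
\begin{equation}\label{twosides}
\E_z\big|\Psi(K_r)-c(\nu(Z_r),v)\,h(K_r,v)\big|\leq\delta/4,\qquad|v|\leq b.
\end{equation}
Let $t(\cdot)$, $q$ and $\eta$ correspond to $M$ and $\kappa$. Starting from $\rho_0=1$, define along the Brownian path
$$
z_j=Z_{\rho_j},\qquad t_j=t(z_j),\qquad\rho_{j+1}=q/t_j,\qquad q_j=q/\rho_j.
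$$
Then $q_{j+1}=t_j\geq2q_j$. The $j$-th block is the range of frequencies from $q_j$ to $t_j$. If $t_j=\infty$, it is the last block, and we put $\rho_l=0$ and $z_l=Y$ for $l>j$, with $T_0=T$. The times $T_{\rho_j}$ are stopping times, and we write $\E^j$ for conditional expectation given $\cF_{T_{\rho_j}}$.

Set $\eta_1=\delta\eta/16$. We fix an integer $m\geq1$ and a number $Q\geq M/(q\kappa)$, both sufficiently large in terms of $\delta$ and $\eta$. From now on constants depend only on $b$, $\delta$ and $\Psi$.

\emph{Step 2. Frequencies resonant along the path.} For fixed $k$ and $\xi$ consider the martingale $X_j$ and its conditional increments $\Delta_j$:
$$
X_j(\xi)=\E^j\big[e^{i\xi\cdot Z_{r_k}}\Psi(K_{r_k})\big],\qquad
\Delta_j(\xi)=\E^j|X_{j+m}(\xi)-X_j(\xi)|^2.
$$
We use the versions given by the strong Markov property, which are continuous in $\xi$. Thus $X_j(\xi)=F_k(z_j,\xi)$ when $\rho_j\geq r_k$. Define the random compact set
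$$
S_k=\Big\{\xi\in\cA_k:\ \inf_j|X_j(\xi)|\geq\delta/2,\quad\sum_j\Delta_j(\xi)\leq4m/\delta\Big\},
$$
and let $\Theta_k\subset S^1$ be the set of its directions.

Suppose that $\xi\in\cA_k$ and $|X_0(\xi)|\geq\delta$. Since $|X_j|\leq1$, stopping when $|X_j|<\delta/2$ shows that the first condition in $S_k$ holds with probability at least $\delta/2$. By orthogonality of increments $\E\sum_j\Delta_j\leq m$, so the second condition fails with probability at most $\delta/4$. Hence $\P(\xi\in S_k)\geq\delta/4$. By Fubini's theorem $|E_k|\leq(4/\delta)\E|\Theta_k|$. It therefore suffices to prove that, almost surely,
\begin{equation}\label{goal}
\sum_k|\Theta_k|\leq C.
\end{equation}
Say that $k$ \emph{belongs to block} $j$ if $Qq_j\leq2^k<Qq_{j+1}$. All but boundedly many $k$ belong to some block. If $k$ belongs to block $j$, then $r_k\leq\kappa\rho_j$.

\emph{Step 3. Counting.} We claim that if $k$ belongs to block $j$, then
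\begin{equation}\label{aj}
|\Theta_k|\leq a_j:=C(j+1)^C2^{-j}.
\end{equation}

First let $l\leq j$, and consider a disc $B(\xi_0,\varrho)$ with $q_l\leq\varrho\leq\min(t_l,2^k/Q)$. Put $f=e^{i\xi_0\cdot Z_{r_k}}\Psi(K_{r_k})$. By \eqref{beurling},
$$
\big|F_k(z_l,\xi_0+\zeta)-\E_{z_l}[fe^{i\zeta\cdot Y}]\big|\leq C_0Q^{-1/2}\leq\delta/4,\qquad|\zeta|\leq\varrho.
$$
By Lemma \ref{strips}(b), the part of $S_k$ in the disc lies in $C$ strips of width $Cq_l$. So
\begin{equation}\label{crude}
S_k\cap\overline B(\xi_0,\varrho)\ \text{ is covered by $C\varrho/q_l$ discs of radius $q_l$.}
\end{equation}

Call an index $l<j$ \emph{bad} for $\xi\in S_k$ if $\Delta_l(\xi)>\eta_1^2$, and \emph{good} otherwise. Each $\xi\in S_k$ has at most $p_0=4m/(\delta\eta_1^2)$ bad indices. Suppose that $l$ is good for both $\xi,\xi'\in S_k$, and that $\zeta=\xi-\xi'$ satisfies $|\zeta|\leq2t_l$. Then $|\zeta|r_k\leq2/Q$ and $|\zeta|\rho_{l+m}\leq2^{1-m}$. By \eqref{beurling}, both $e^{i\zeta\cdot Z_{r_k}}$ and $e^{i\zeta\cdot z_{l+m}}$ are close to $e^{i\zeta\cdot Y}$ in conditional $L^1$ norm. From the definition of $X_{l+m}$ we get
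\begin{align*}
\E^l\big|X_{l+m}(\xi)-e^{i\zeta\cdot Y}X_{l+m}(\xi')\big|
&\leq\E^l|e^{i\zeta\cdot Z_{r_k}}-e^{i\zeta\cdot z_{l+m}}|+\E^l|e^{i\zeta\cdot z_{l+m}}-e^{i\zeta\cdot Y}|\\
&\leq3C_0(Q^{-1/2}+2^{-m/2})\leq2\eta_1.
\end{align*}
As $l$ is good, it follows that $\E^l|X_l(\xi)-e^{i\zeta\cdot Y}X_l(\xi')|\leq4\eta_1$. Since $|X_l(\xi')|\geq\delta/2$, the variable $e^{i\zeta\cdot Y}$ is within $8\eta_1/\delta$ of a constant in $L^1(\P_{z_l})$. Therefore
\begin{equation}\label{near}
\E_{z_l}|e^{i\zeta\cdot V}-1|\leq16\eta_1/\delta=\eta.
\end{equation}

Split $S_k$ into at most $(j+1)^{p_0}$ classes according to the set of bad indices. Fix a class, and let $N_l$ be the least number of closed discs of radius $q_l$ that cover it. The annulus $\cA_k$ is covered by $C$ discs of radius $2^k/Q<t_j$, so \eqref{crude} gives $N_j\leq C2^k/q_j$. Recall that $q_{l+1}=t_l$. If $l<j$ is bad, then \eqref{crude} gives $N_l\leq C(q_{l+1}/q_l)N_{l+1}$. If $l$ is good, take a maximal $q_l$-separated subset of the class in each disc of radius $t_l$. By \eqref{near} and Lemma \ref{gain},
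$$
N_l\leq\frac12\,\frac{q_{l+1}}{q_l}\,N_{l+1}.
$$
Hence $N_0\leq C2^{-j}2^k$. The directions of the points of $\cA_k$ in one disc of radius $q_0=q$ have measure at most $C2^{-k}$. This proves \eqref{aj}.

\emph{Step 4. Summation within a block.} At most $1+\log_2Q$ of the $k$ belonging to block $j$ satisfy $2^k>t_j$, and they contribute at most $Ca_j$ to \eqref{goal}. Let $I$ be the set of the remaining ones, for which $Qq_j\leq2^k\leq t_j$. If $I$ is nonempty, then $t_j>M/\rho_j$, so $z_j$ is flat. Let $n=n(z_j)$, and let $L$ be the line in \eqref{line} for $t=t_j$. Then \eqref{flathyp} holds at $z_j$ for every $r=r_k$ with $k\in I$.

Since $\E[e^{i\xi\cdot Y}|\cF_{T_r}]=e^{i\xi\cdot Z_r}h(K_r,r\xi)$, inequality \eqref{twosides} gives
$$
\Big|F_k(z_j,\xi)-\sum_{\nu=\pm n}c(\nu,r_k\xi)\,\E_{z_j}\big[e^{i\xi\cdot Y};\ \nu_k=\nu\big]\Big|\leq\delta/4,\qquad\xi\in\cA_k.
$$
So if $\xi\in S_k$, one of these two expectations has modulus at least $2\delta_1$. By Lemma \ref{flips} we can split $I$ into $C$ intervals, on each of which $\P_{z_j}(\nu_k\neq\nu_{k_0})\leq\delta_1$, where $k_0$ is the first element of the interval. Apply Lemma \ref{strips}(b) to the indicators of the events $\{\nu_{k_0}=\pm n\}$. It follows that $\bigcup_{k\in I}S_k$ is covered by $C$ strips parallel to $n$, of width $2M/\rho_j$. This width is at most $2^{k+1}$ for each $k\in I$.

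Fix one strip, and let $p$ be the supremum of $|\xi\cdot n^\perp|$ over it. If the strip meets $\cA_k$ with $k\in I$, then $p\leq(b+2)2^k$, and the directions of the intersection have measure at most $Cp2^{-k}$. In view of \eqref{aj}, the strip contributes at most
$$
\sum_{k:\ p\leq(b+2)2^k}\min(a_j,Cp2^{-k})\leq\sum_{k:\ p\leq(b+2)2^k}(Ca_jp2^{-k})^{1/2}\leq Ca_j^{1/2}
$$
to $\sum_{k\in I}|\Theta_k|$. Since $\sum_j(a_j+a_j^{1/2})\leq C$, we obtain \eqref{goal}.
\end{proof}

\section{Proofs of the theorems}

\noindent\textbf{Proof of Theorem \ref{T1}.} Let $D$ be simply connected. We have
$$
\widehat{\omega^x}(\xi)=\E_x\big[e^{i\xi\cdot Z_{r_k}}h(K_{r_k},r_k\xi)\big].
$$
The functions $h(\cdot,v)$ with $1\leq|v|\leq2$ form a compact subset of $\cC$. Applying Lemma \ref{main}, with $\delta/2$, to a finite $\delta/2$-net of this set gives \eqref{universal}. Consequently there is a null set $\cN$ such that $\widehat{\omega^x}(t\theta)\to0$ for $\theta\notin\cN$ and all $x$ in a countable dense subset of $D$. By equicontinuity of bounded harmonic functions this holds for all $x\in D$.

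Let $f\in L^1(\omega^x)$. Then $f_r=\E_x[f(Y)|\cF_{T_r}]$ tends to $f(Y)$ in $L^1$ as $r\to0$. For fixed $r$ and $\theta\notin\cN$, dominated convergence gives
$$
\E_x[f_re^{it\theta\cdot Y}]=\E_x\big[f_r\,\widehat{\omega^{Z_r}}(t\theta)\big]\to0.
$$
This proves \eqref{decay} for simply connected domains.

For general $D$, let $K^{(l)}$ be the union of the components of $D^c$ of diameter at least $1/l$. It is a closed set. Let $B$ be a disc with rational centre and radius, and diameter less than $1/l$. Then $K^{(l)}\cup B^c$ is connected, so the components of $B\setminus K^{(l)}$ are simply connected. As $l$ and $B$ vary, we obtain countably many such domains $U_1,U_2,\dots$.

By hypothesis, $Y$ almost surely lies in some $K^{(l)}$. Then, from some rational time on, the path stays in one of the $U_j$ until it leaves that domain at $Y$. By the Markov property, $\omega^x$ is absolutely continuous with respect to $\sum_j2^{-j}\omega_{U_j}$, for any choice of poles. So $f\omega^x=\sum_jf_j\omega_{U_j}$, with convergence in total variation, and \eqref{decay} holds with $\cN=\bigcup_j\cN(U_j)$. The convergence of $u_\e$ follows from \eqref{poisson} and uniform approximation of $g$ by trigonometric polynomials.

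For the counterexample, let $E$ be the set of sums $\sum_{l\geq1}e_l2^{-l}$ with $e_l\in\{0,1\}$, where $e_l=0$ whenever $2^j<l\leq2^j+j$ for some $j\geq1$. This compact set has dimension one, hence positive capacity. With $n_j=2^{2^j}$ we have $\dist(n_js,\Z)\leq2^{-j}$ for $s\in E$. Let $D=B(0,2)\setminus(E\times\{0\})$. The part of $\omega^x$ on the circle is absolutely continuous, so its Fourier transform vanishes at infinity. Take $t_j=2\pi n_j/|\theta_1|$ if $\theta_1\neq0$, and $t_j=j$ otherwise. Then $\widehat{\omega^x}(t_j\theta)\to\omega^x(E\times\{0\})>0$. \hfill$\square$

\bigskip
\noindent\textbf{Proof of Theorem \ref{T2}.} For $f\in H^1(\R^d)$ let $Pf$ be the solution with $Pf-f\in H_0^1(D)$, extended by $f$ outside $D$. By the energy estimate, $P$ is bounded on $H^1(\R^d)$. Under our assumptions every solution $u$ satisfies
\begin{equation}\label{localbound}
|u(x)|\leq Cd(x)^{-d/2}\|u\|_{L^2(B(x,d(x)/2))}.
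\end{equation}
Together with the inequalities of H\"older and Sobolev, this gives $|Pf(x)|\leq Cd(x)^{1-d/2}\|f\|_{H^1}$. So $f\mapsto Pf(x)$ is a matrix-valued distribution in $H^{-1}(\R^d)$, supported in $\overline D$. Its Fourier transform $v(x,\xi)$ is the value at $x$ of the matrix solution with data $e^{i\xi\cdot y}I$. Apply Plancherel's theorem to this distribution and to its products with the coordinate functions. Writing $\|\cdot\|$ for the norm of $L^2(D,d(x)^{d-2}dx)$, we get
$$
\int_{\R^d}\big(\|v(\cdot,\xi)\|^2+\|\nabla_\xi v(\cdot,\xi)\|^2\big)\frac{d\xi}{1+|\xi|^2}\leq C|D|.
$$
For $s\geq1$ set $U_s(\theta)=\sup_{t\geq s}t^{(d-3)/2}\|v(\cdot,t\theta)\|$. By the Sobolev inequality on rays,
$$
\int_{S^{d-1}}U_s^2\,d\theta\leq C\int_{|\xi|\geq s}\big(\|v\|^2+\|\nabla_\xi v\|^2\big)\frac{d\xi}{|\xi|^2}\to0,\qquad s\to\infty.
$$
By \eqref{localbound}, $|v(x,\xi)|\leq Cd(x)^{1-d}\|v(\cdot,\xi)\|$. Expanding $g$ in its Fourier series, we obtain for $\e\leq c/s$
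$$
d(x)^{d-1}|u_\e(x)-\overline g|\leq C\e^{(d-3)/2}\sum_{m\neq0}|c_m|\,U_s(Rm/|m|).
$$
The last sum decreases with $s$. Its norm in $L^2(SO(d))$ is at most $C\|U_s\|_{L^2}\sum|c_m|$, which tends to zero. Hence the sum tends to zero for almost every $R$. \hfill$\square$

\bigskip
\noindent\textbf{Proof of Theorem \ref{T3}.} Apply Lemma \ref{main} with $x$ in a countable dense subset $D_0$ of $D$, with $\Psi$ in a countable dense subset of $\cC$, and with $b$ and $1/\delta$ integers. Let $\cN$ be the union of the sets $\limsup_kE_k$. By the Borel--Cantelli lemma it has measure zero. For $\theta\notin\cN$, $x\in D_0$ and every $b$,
\begin{equation}\label{decor}
\sup_{t>0:\ t\theta\in\cA_k}\big|\E_x\big[e^{it\theta\cdot Z_{r_k}}\Psi(K_{r_k})\big]\big|\to0,\qquad k\to\infty,
\end{equation}
uniformly for $\Psi$ in compact subsets of $\cC$.

Assume $\|g\|_\infty\leq1$. By scaling, $u_\e^\tau(z)=\Phi((D^c-z)/\e,\tau+z/\e)$. So Lemma \ref{mean} gives, for $\lambda\geq1$ and $r=\lambda\e\leq d(x)$,
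\begin{equation}\label{rep}
\big|u_\e^\tau(x)-\E_x\Phi(\lambda K_r,\tau+Z_r/\e)\big|\leq C\lambda^{-\gamma}.
\end{equation}
Averaging over $\tau$ we get
\begin{equation}\label{repav}
\big|\overline u_\e(x)-\E_x\overline\Phi(\lambda K_{\lambda\e})\big|\leq C\lambda^{-\gamma}.
\end{equation}

Fix $x\in D_0$ and $M\geq1$. For small $\e$ choose $k$ with $\lambda:=r_k/\e\in[M,2M]$. By Lemma \ref{cont}, $\Phi(\lambda K,\tau)$ is uniformly continuous on $[M,2M]\times\cX\times\R^d/\Lambda$. It is therefore within $M^{-\gamma}$ of a finite Fej\'er sum
$$
\overline\Phi(\lambda K)+\sum_{m\in\Lambda^*\setminus\{0\}}\Psi_{m,\lambda}(K)\,e^{im\cdot\tau},
$$
where the $\Psi_{m,\lambda}$ range over a compact subset of $\cC$. Insert this sum in \eqref{rep}. The term with index $m$ becomes
$$
e^{im\cdot\tau}\,\E_x\big[e^{i(m/\e)\cdot Z_{r_k}}\Psi_{m,\lambda}(K_{r_k})\big].
$$
Since $r_k|m/\e|=\lambda|m|$ and $m/|m|\notin\cN$, it tends to zero by \eqref{decor}. Comparing with \eqref{repav}, we find
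$$
\limsup_{\e\to0}\ \sup_\tau|u_\e^\tau(x)-\overline u_\e(x)|\leq CM^{-\gamma}.
$$
As $M$ is arbitrary, the limit is zero. By the De Giorgi--Nash estimate, convergence on $D_0$ implies locally uniform convergence in $D$. Now \eqref{formula} follows from \eqref{repav} with $\lambda=M$. \hfill$\square$

\bigskip
\noindent\textbf{Proof of Theorem \ref{T4}.} By linearity we may assume that $g$ is real.

\noindent\textbf{Part (a).} Lemma \ref{mean} for a half-space, averaged over $\tau$, gives
$$
\big|\overline\Phi(\{y\cdot n\geq M'\})-\overline\Phi(\{y\cdot n\geq M\})\big|\leq CM^{-\gamma},\qquad M'\geq M\geq1.
$$
So $g^*$ exists. Write $K_r=r^{-1}(D^c-Y)+r^{-1}(Y-Z_r)$. The second term is bounded in probability by \eqref{tail}, and $\dist(0,K_r)=1$. Hence $K_r\to\{y\cdot n(Y)\geq1\}$ in probability. Let $\e\to0$ and then $M\to\infty$ in \eqref{formula}.

\medskip
\noindent\textbf{Part (b).} Let $F$ be real and continuous on $\cX$. For $c\in\C^*$ and $d(z)\geq|c|$ set
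$$
v(z,c)=\E_zF\big(c^{-1}(D^c-Z_{|c|})\big).
$$
This is harmonic in $z$ on $\{d>|c|\}$. Lemma \ref{cont}(a) and the compactness of $\cX$ give two facts. First, for fixed $Q>1$, the value of $v(z,c)$ at a point with $d(z)=Q|c|$ is a uniformly continuous function of the set $(D^c-z)/(Qc)\in\cX$. Second, by the Markov property at distance $2|c|$, there is a function $\varpi$ with $\varpi(0+)=0$ such that
\begin{equation}\label{slow}
|v(z,c)-v(z,c')|\leq\varpi(\eta)\qquad\text{if }d(z)\geq2|c|,\ |c'/c-1|\leq\eta\leq1/2.
\end{equation}

Fix a coset of $G$ in $\C^*$. Let $m^+(Q)$ and $m^-(Q)$ be the supremum and infimum of $v(z,c)$ over $c$ in this coset and $d(z)\geq Q|c|$. By the maximum principle it suffices to take $d(z)=Q|c|$ here. Let $m^\pm$ be the limits of these monotone quantities as $Q\to\infty$. We show that $m^+=m^-$.

By a \emph{piece} we mean an arc $f(\Gamma)\subset\partial D$, where $f$ is one of the maps $z\mapsto az+a'$ in the definition, composed with a word in the $f_i$. Fix $p\in\Gamma$ which is not an endpoint. Since a quasicircle has bounded turning, there is $\rho>0$ such that $\partial D\cap B(f(p),\rho|f'|)\subset f(\Gamma)$ for every piece. The set $f^{-1}(D)\cap B(p,\rho)$ is then the same for all pieces. Indeed, the oriented curves $f^{-1}(\partial D)$ agree in this disc. So their winding numbers differ there by a constant, and the constant is zero because each takes the same two values.

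By \eqref{tail}, choose $\lambda\geq1$ such that a path from any $y$ leaves $B(y,\lambda d(y))$ before time $T$ with probability at most $1/2$. Fix $y_0\in f^{-1}(D)$ so close to $p$ that $B(y_0,4\lambda|y_0-p|)\subset B(p,\rho)$.

Let $0<\eta<1/2$, let $Q$ be large, and let $Q'$ be much larger. Choose $c,c'$ in the coset and points $z,z'$ with
$$
d(z)=Q'|c|,\quad d(z')=Q'|c'|,\quad v(z,c)\geq m^+-1/Q,\quad v(z',c')\leq m^-+1/Q.
$$
Take pieces $f(\Gamma)$ and $\tilde f(\Gamma)$ containing boundary points nearest to $z$ and $z'$, with $|f'|\approx d(z)$ and $|\tilde f'|\approx d(z')$. Then $\tilde f'c/(f'c')$ lies in a fixed compact subset of $G$. Quotients of products of the $a_i$ are dense in $G$. So, after composing $f$ and $\tilde f$ with words from a finite set depending only on $\eta$, we may assume that
$$
|sc/c'-1|\leq\eta,\qquad s:=\tilde f'/f'\in G.
$$
Put $S=\tilde f\circ f^{-1}$, $y=f(y_0)$ and $y'=Sy$. A quasidisc is a uniform domain. Hence $y$ is joined to $z$ by a Harnack chain of length at most $C(\eta)$, which stays in $\{d>Q|c|\}$ when $Q'$ is large. The same holds for $y'$ and $z'$. Apply Harnack's inequality to $m^+(Q)-v(\cdot,c)$ and to $v(\cdot,c')-m^-(Q)$. For large $Q$ we get
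\begin{equation}\label{ends}
v(y,c)\geq m^+-\eta,\qquad v(y',c')\leq m^-+\eta.
\end{equation}

The similarity $S$ maps $D\cap B(y,4\lambda d(y))$ onto $D\cap B(y',4\lambda d(y'))$. Thus $v(\cdot,c)-v(S\cdot,sc)$ is harmonic in $B(y,\lambda d(y))\cap\{d>Q|c|\}$, and is bounded there by $m^+(Q)-m^-(Q)$. On the part of the boundary where $d=Q|c|$, it tends to zero uniformly as $Q'\to\infty$. This follows from the first fact above, since the two rescaled sets agree in a disc whose radius tends to infinity. By the choice of $\lambda$,
$$
|v(y,c)-v(y',sc)|\leq\tfrac12\big(m^+(Q)-m^-(Q)\big)+o(1).
$$
Combine this with \eqref{slow} and \eqref{ends}, and let $Q'\to\infty$ and then $Q\to\infty$. The result is $m^+-m^-\leq2\eta+\varpi(\eta)+\frac12(m^+-m^-)$. Letting $\eta\to0$ gives $m^+=m^-$.

So $v(x,c)$ has a limit $F^*$, independent of $x$, as $c\to0$ within each coset. The group $\C^*/G$ is compact, because $G$ contains a contraction. By \eqref{slow}, $F^*$ is a continuous function on it, and $v(x,c)-F^*(c)\to0$ as $c\to0$ in $\C^*$.

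Take $F(K)=\overline\Phi(MK)$, and set $\varphi_M(\e)=F^*(M\e)$. By \eqref{formula},
$$
\limsup_{\e\to0}|u_\e(x)-\varphi_M(\e)|\leq CM^{-\gamma}.
$$
The differences $\varphi_M-\varphi_{M'}$ are almost periodic in $\log\e$, so the supremum of their modulus equals its upper limit at $0$. Hence $\varphi_M$ converges uniformly as $M\to\infty$. The limit $\varphi$ has the stated properties, and the convergence is locally uniform in $x$ by equicontinuity.

\medskip
\noindent\textbf{Part (c).} Let $\Lambda=\Z^2$, $g(y)=\cos2\pi y_2$ and $A=\operatorname{diag}(1+g/2,1)$. Since $\dv A=0$, the homogenized matrix is the mean of $A$, which is the identity. We first compute $g^*$.

Let $w^\tau$ solve \eqref{cell} with $K=\{y\cdot n\geq0\}$. The equation reads $\partial_j\partial_l(A_{jl}(y+\tau)w^\tau)=0$. The means of $A_{jl}(y+\tau)w^\tau(y)$ over $\tau$ depend only on $y\cdot n$. So the mean of $(A(y+\tau)n\cdot n)\,w^\tau(y)$ is a bounded affine function of $y\cdot n$, hence a constant. On the boundary it equals $n_1^2/4$. Far from the boundary $w^\tau$ is nearly constant on unit squares. Averaging over such a square shows that the constant is also $g^*(n)$. Thus $g^*(n)=n_1^2/4$.

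For the medium rotated by $R$, the function $\overline\Phi(K)$ is replaced by $\overline\Phi(R^TK)$. By \eqref{repav} and the proof of (a), in any polygon we have
$$
\overline u_\e(x)\to\tfrac14\int(n\cdot Re_1)^2\,d\omega^x\qquad\text{uniformly in }R.
$$
Let $(\theta_j)$ be dense in $S^1$. We construct Jordan polygons $D_1\subset D_2\subset\dots\subset B(0,1)$ containing $0$, such that all normals of $D_j$ are within $1/j$ of $\pm\theta_j$. Such a $D_j$ can be found in any neighbourhood of $\overline{D}_{j-1}$, by approximating a slightly larger curve with a fine zigzag in two nearly parallel directions. Given $D_j$, choose $\e_j<1/j$ such that the averaged solution in $D_j$ satisfies
$$
\big|\overline u_{\e_j}(0)-\tfrac14(\theta_j\cdot Re_1)^2\big|\leq1/j\qquad\text{for all }R.
$$
Then choose a finite set outside $\overline D_j$ which comes within $\delta_j$ of every point of $\partial D_j$, and keep it outside the closures of all later polygons.

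The domain $D=\bigcup_jD_j$ is simply connected, and each point of $\partial D_j$ is within $\delta_j$ of $D^c$. The modulus of continuity in Lemma \ref{cont}(b) does not depend on $D$, $\tau$ or $R$. So if $\delta_j$ is small enough, the solution $u^\tau_{\e_j}$ in $D$ is within $1/j$ of the oscillating data on $\partial D_j$. By the maximum principle, the last displayed inequality holds for $D$ with $2/j$ in place of $1/j$. Therefore $\overline u_\e(0)$ has both $0$ and $1/4$ as limit points, for every $R$. By Theorem \ref{T3} the same is true of $u_\e(0)$ for almost every $R$. \hfill$\square$

\begin{thebibliography}{99}
\footnotesize

\bibitem{ASS1} H. Aleksanyan, H. Shahgholian, P. Sj\"olin, Applications of Fourier analysis in homogenization of Dirichlet problem I. Pointwise estimates, J. Differential Equations 254 (2013), 2626--2637.

\bibitem{ASS2} H. Aleksanyan, H. Shahgholian, P. Sj\"olin, Applications of Fourier analysis in homogenization of the Dirichlet problem: $L^p$ estimates, Arch. Ration. Mech. Anal. 215 (2015), 65--87.

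\bibitem{AKMP} S. Armstrong, T. Kuusi, J.-C. Mourrat, C. Prange, Quantitative analysis of boundary layers in periodic homogenization, Arch. Ration. Mech. Anal. 226 (2017), 695--741.

\bibitem{BLP} A. Bensoussan, J.-L. Lions, G. Papanicolaou, Asymptotic Analysis for Periodic Structures, North-Holland, 1978.

\bibitem{F} W. M. Feldman, Homogenization of the oscillating Dirichlet boundary condition in general domains, arXiv:1303.1854.

\bibitem{GaM} J. B. Garnett, D. E. Marshall, Harmonic Measure, Cambridge University Press, 2005.

\bibitem{GM} D. G\'erard-Varet, N. Masmoudi, Homogenization and boundary layers, Acta Math. 209 (2012), 133--178.

\bibitem{Ha} G. Hal\'asz, Estimates for the concentration function of combinatorial number theory and probability, Period. Math. Hungar. 8 (1977), 197--211.

\bibitem{HW} W. K. Hayman, J.-M. G. Wu, Level sets of univalent functions, Comment. Math. Helv. 56 (1981), 366--403.

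\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen, O. Martio, Nonlinear Potential Theory of Degenerate Elliptic Equations, Oxford University Press, 1993.

\bibitem{Ka} R. Kaufman, On Hausdorff dimension of projections, Mathematika 15 (1968), 153--155.

\bibitem{Kh} O. Khalil, Exponential mixing via additive combinatorics, arXiv:2305.00527.

\bibitem{KLS} S. Kim, K.-A. Lee, H. Shahgholian, Homogenization of the boundary value for the Dirichlet problem, arXiv:1201.6683.

\bibitem{PSS} Y. Peres, W. Schlag, B. Solomyak, Sixty years of Bernoulli convolutions, in: Fractal Geometry and Stochastics II, Birkh\"auser, 2000, 39--65.

\bibitem{Sh} Z. Shen, Periodic Homogenization of Elliptic Systems, Birkh\"auser, 2018.

\bibitem{SZ1} Z. Shen, J. Zhuge, Boundary layers in periodic homogenization of Neumann problems, arXiv:1610.05273.

\bibitem{SZ2} Z. Shen, J. Zhuge, Regularity of homogenized boundary data in periodic homogenization of elliptic systems, arXiv:1707.03160.

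\bibitem{SZ3} Z. Shen, J. Zhuge, Large-scale harmonic measures and nontangential maximal functions in periodic homogenization, arXiv:2603.21902.

\bibitem{Z} J. Zhuge, Homogenization and boundary layers in domains of finite type, arXiv:1612.05383.

\end{thebibliography}

\end{document}
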